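\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}_+}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{\bfseries Sharp Bounds and Rigidity for Isolated Boundary Singularities of the Critical Semilinear Elliptic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

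\begin{abstract}
We study positive solutions of $-\Delta u=u^{(N+2)/(N-2)}$ that vanish on the boundary except at one point, without assuming periodicity, symmetry or a growth bound. Wang and Xiong (2026) constructed a continuum of log-periodic solutions in the half-space and deduced that the scale-invariant upper bound cannot hold with a universal constant. We prove that this bound nevertheless holds for each solution, in every $C^2$ domain. The Pohozaev invariant $H$ is nonnegative and vanishes exactly at removable singularities. When $H>0$, the best constant in the bound is comparable to $H^{-1/2}$. For small $H>0$ the half-space solution is unique up to dilation and lies on the Wang--Xiong continuum, and every local solution with this invariant is asymptotic to one of its dilations at an algebraic rate.
\end{abstract}

\section{Introduction}

Let $N\ge3$, $p=\frac{N+2}{N-2}$ and $a=\frac{N-2}2$. By the theorem of Caffarelli--Gidas--Spruck \cite{CGS}, a positive solution of $-\Delta u=u^p$ in a punctured ball satisfies
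\begin{equation}\label{eq:scale}
 u(x)\le C|x|^{-a}
\end{equation}
near the origin, and it is either regular or asymptotic to a Fowler solution. The Pohozaev invariant decides between the two cases and determines the Fowler solution up to dilation; see also Korevaar--Mazzeo--Pacard--Schoen \cite{KMPS}.

Less is known when the singular point lies on the boundary. Bidaut-V\'eron--Ponce--V\'eron \cite{BVPV07,BVPV11} treated subcritical exponents and asked what happens at the critical one. Xiong \cite{X} proved \eqref{eq:scale} outside every cone around the inner normal. The model problem is
\begin{equation}\label{eq:half}
 -\Delta u=u^p,\quad u>0\quad\text{in }\R^N_+,\qquad u=0\quad\text{on }\partial\R^N_+\setminus\{0\}.
\end{equation}
Solutions are understood to be continuous up to the boundary away from $0$. With $t=-\log|x|$, $z=x/|x|$ and $v=|x|^au$, the problem becomes
\begin{equation}\label{eq:cyl}
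 \cL v:=-v_{tt}-\Delta_zv+a^2v=v^p,\quad v>0\quad\text{in }\Sigma:=\R\times\Sp,\qquad v=0\quad\text{on }\partial\Sigma.
\end{equation}
We call solutions of \eqref{eq:cyl} \emph{entire}. Their Hamiltonian, or Pohozaev invariant,
\begin{equation}\label{eq:H}
 H(v)=\int_{\Sp}\Bigl(\frac12\bigl(|\nabla_zv|^2+a^2v^2-v_t^2\bigr)-\frac{v^{p+1}}{p+1}\Bigr)\dd\sigma,
\end{equation}
does not depend on $t$.

Answering a question of del Pino--Musso--Pacard \cite{DMP}, Wang--Xiong \cite[Theorem 1.1]{WX} constructed a noncompact continuum $\mathscr C$ of periodic entire solutions issuing from the stationary one. Its nonstationary members are \emph{bumpy}: after a translation they are even in $t$ and strictly decreasing on half a period. Periods and energies are bounded on $\mathscr C$. Blow-up along $\mathscr C$ forces the period to tend to the number $T^*$ defined by
\begin{equation}\label{eq:Tstar}
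 2\sum_{\ell\ge1}g(\ell T^*)=2^{2-N},\qquad
 g(t):=\bigl(2\sinh\tfrac t2\bigr)^{2-N}-\bigl(2\cosh\tfrac t2\bigr)^{2-N}.
\end{equation}
By \cite[Theorem 1.2]{WX}, $\mathscr C$ contains a continuous family of bumpy solutions $v_\mu$, $0<\mu<\mu_0$, with least period $T(\mu)$ and maximum at $P=(0,e_N)$, such that
\begin{equation}\label{eq:family}
 T(\mu)\to T^*,\qquad \|v_\mu\|_{L^\infty}\to\infty\qquad\text{as }\mu\downarrow0.
\end{equation}
This family is unique among bumpy periodic solutions with a large maximum and a period close to $T^*$.

These results show that the constant in \eqref{eq:scale} cannot be universal. They do not decide whether a single solution can violate \eqref{eq:scale}, for instance through a sequence of ever higher bubbles along the normal. Nor do they cover solutions that are not periodic and bumpy. Our main theorem applies to all solutions.

\begin{theorem}\label{thm:main}
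Let $N\ge3$. There are constants $C,H_*,M_*>0$, depending only on $N$, with the following properties.
\begin{enumerate}
\item Every entire solution $v$ satisfies $0<H\le C$, where $H=H(v)$, and
\begin{equation}\label{eq:bounds}
 C^{-1}H^{1/2}z_N\le v\le CH^{-1/2}z_N,\qquad \sup_\Sigma v\ge C^{-1}H^{-1/2}.
\end{equation}
Moreover, $\int_t^{t+1}\!\int_{\Sp}v^{p+1}\le C$ for all $t$.
\item For each $H\in(0,H_*)$ there is exactly one entire solution $V_H$ with Hamiltonian $H$, up to translation in $t$. It is one of the solutions $v_\mu$. In particular, it is periodic and bumpy and belongs to $\mathscr C$. Its least period $T_H$ tends to $T^*$ as $H\downarrow0$.
\item Every entire solution with $\sup v>M_*$ is a translate of some $V_H$. The entire solutions that are not translates of members of $\mathscr C$, if there are any, form a relatively compact set in $C^2_{\rm loc}(\overline\Sigma)$.
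\end{enumerate}
\end{theorem}

Now let $\Omega$ coincide near $0$ with $\{x_N>\psi(x')\}$, where $\psi\in C^2$, $\psi(0)=0$ and $\nabla\psi(0)=0$. A \emph{local solution} is a positive solution of $-\Delta u=u^p$ in $\Omega$ near $0$ that vanishes continuously on $\partial\Omega\setminus\{0\}$ near $0$. Write $d(x)=\operatorname{dist}(x,\partial\Omega)$.

\begin{theorem}\label{thm:local}
For every local solution $u$, the limit
\[
 H=H(u):=\lim_{r\to0}\int_{\Omega\cap\partial B_r}\Bigl(\frac r2|\nabla u|^2-r(\partial_ru)^2-au\,\partial_ru-\frac{r\,u^{p+1}}{p+1}\Bigr)\dd S
\]
exists and is nonnegative.
\begin{enumerate}
\item $H=0$ if and only if the singularity is removable, that is, $u(x)\to0$ as $x\to0$.
\item If $H>0$, then, with $C=C(N)$ and for $x$ sufficiently close to $0$,
\[
 C^{-1}H^{1/2}\frac{d(x)}{|x|^{N/2}}\le u(x)\le CH^{-1/2}\frac{d(x)}{|x|^{N/2}}.
\]
Moreover, $\limsup_{x\to0}|x|^au(x)\ge C^{-1}H^{-1/2}$.
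\item If $0<H<H_*$, there are $\tau\in\R$ and $\beta=\beta(N)>0$ such that
\[
 u(x)=|y|^{-a}\,V_H\bigl(-\log|y|-\tau,\,y/|y|\bigr)\bigl(1+O(|x|^\beta)\bigr),
 \qquad y=(x',x_N-\psi(x')).
\]
\end{enumerate}
\end{theorem}

Thus \eqref{eq:scale} holds for every local solution, also inside the cone left open in \cite{X}.

The proofs start from the blow-up analysis of Schoen \cite{S}, Li \cite{Li} and Chen--Lin \cite{CL}. A blow-up limit is a harmonic function with possibly infinitely many poles, subject to balancing conditions of the kind found by Bahri--Li--Rey \cite{BLR}. We show that the poles lie on the normal axis. The bounds then follow from the positivity of $H$, which we obtain by writing $H$ as the Wronskian of two positive solutions of a linearized equation.

For uniqueness, we prove by a convexity identity that the periodic chain of poles with spacing $T^*$ is the only balanced chain with two-sided bounds, and that it is infinitesimally rigid. We transfer this to solutions by subtracting local Pohozaev identities, a device used by Deng--Lin--Yan \cite{DLY} to prove periodicity of bubbling solutions. The resulting improvement-of-decay argument is in the spirit of \cite{KMPS}.

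One expects uniqueness for \emph{every} value of $H$. We do not prove this: $H_*$ comes from a compactness argument, and the compact range $H\ge H_*$ remains unclassified. The conjecture of \cite{WX} that $T^*$ is the supremum of the periods on $\mathscr C$ also remains open. Complete classifications by the Hamiltonian were recently obtained for two related problems, by Jin--Liao--Xiong \cite{JLX} for the boundary Yamabe equation (see also Bogo \cite{B}) and by Wei--Yang \cite{WY} for the planar cubic Schr\"odinger equation. In those problems the profiles are bounded by a universal constant, which fails here.

\medskip
\noindent\textit{Organization of the paper.}
Section \ref{sec:blowup} describes the possible limits of sequences of solutions. In Section \ref{sec:bounds} we prove Theorem \ref{thm:main}(i) and Theorem \ref{thm:local}(i), (ii). Section \ref{sec:chains} treats balanced chains, and Section \ref{sec:unique} proves the remaining statements.

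\medskip
\noindent\textit{Notation.}
We write $\gamma=N/2=a+1$ and $z_N=\cos\theta$. The point $z_0\in\Sp$ is fixed with $\theta=\pi/6$, and
\[
 \eps(t):=v(t,z_0).
\]
Geodesic balls in the cylinder are denoted by $\cB_r(X)$, and a bar over a point denotes reflection in the last coordinate. The standard bubble is $U(y)=\bigl(1+\frac{|y|^2}{N(N-2)}\bigr)^{-a}$, and $b=(N(N-2))^a$. For $X=(t,z)$ and $Y=(s,\eta)$ put
\[
 \Gamma(X,Y)=\bigl(2\cosh(t-s)-2z\cdot\eta\bigr)^{-a},\qquad K(X,Y)=\Gamma(X,Y)-\Gamma(X,\bar Y).
\]
Up to a constant factor, $K$ is the Dirichlet Green function of $\cL$ on $\Sigma$, and $K((t,e_N),P)=g(|t|)$. We write $A\asymp B$ if $C^{-1}B\le A\le CB$, and we fix an exponent $q>N$.

\section{Blow-up analysis}\label{sec:blowup}

\subsection{Preliminaries}

Fix a smooth function $\chi$ on $\overline{\Sp}$ that equals $1$ near the equator and $0$ for $\theta\le\pi/4$. For a local solution $u$, set $\Theta(y)=y+\chi(y/|y|)\psi(y')e_N$. The \emph{profile} of $u$ is $v(t,z)=|y|^au(\Theta(y))$, where $y=e^{-t}z$. For large $t$ it vanishes on $\partial\Sigma$ and solves
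\begin{equation}\label{eq:profile}
 \cL v=v^p+\mathcal Ev.
\end{equation}
Here $\mathcal E$ is a linear second order operator whose coefficients are continuous, are $O(e^{-t})$, and vanish for $\theta\le\pi/4$.

We call a sequence $v_n$ \emph{admissible} if its terms are entire solutions, or if they are translates of profiles such that the correspondingly dilated solutions $u_n$ are defined in $\{x_N>\psi_n(x')\}\cap B_{R_n}$, with $R_n\to\infty$ and $\sup|D^2\psi_n|\to0$. The underlying solution may depend on $n$. Any sequence of profiles becomes admissible if it is translated far enough.

We use three known facts. The first is the Liouville theorem of Gidas--Spruck \cite{GS}: no solution of \eqref{eq:half} vanishes continuously at $0$. The second is linear theory. In a region where $u_n$ is uniformly bounded, it solves a linear equation with bounded potential, so the interior and boundary Harnack inequalities and the $W^{2,q}$ estimates apply. In particular, $u_n\asymp u_n(x_0)\operatorname{dist}(\cdot,\partial\Omega_n)$ locally in such a region, where $\Omega_n$ is the domain of $u_n$ and $x_0$ is a fixed interior point. The third is the description of interior blow-up, which goes back to \cite{S,Li,CL}. The local form below is a consequence of Li--Nguyen \cite[Theorem 1.1]{LN}.

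\begin{lemma}\label{lem:interior}
Let $u_n$ be positive solutions of $-\Delta u=u^p$ on open sets exhausting a connected open set $D$, and suppose that $u_n$ is unbounded on some compact subset of $D$. Along a subsequence, there is a nonempty set $Z$, locally finite in $D$, such that $u_n$ is locally bounded in $D\setminus Z$. For each $\xi\in Z$ there are local maximum points $\xi_n\to\xi$ with $M_n=u_n(\xi_n)\to\infty$ such that
\begin{equation}\label{eq:bubble}
\begin{gathered}
 u_n(x)\asymp M_nU\bigl(M_n^{1/a}(x-\xi_n)\bigr)\quad\text{in a fixed ball about }\xi,\\
 M_n^{-1}u_n(\xi_n+M_n^{-1/a}y)\to U(y)\quad\text{in }C^2_{\rm loc}(\R^N).
\end{gathered}
\end{equation}
\end{lemma}

In this situation, fix $x_0\in D\setminus Z$. By Harnack's inequality $u_n(x_0)\asymp M_n^{-1}$, and a subsequence of $u_n/u_n(x_0)$ converges to a positive harmonic function $G$ on $D\setminus Z$. Integrating $u_n^p$ near $\xi$ and using \eqref{eq:bubble}, we find
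\[
 G=\Lambda_\xi|x-\xi|^{2-N}+h\quad\text{near }\xi,\qquad \Lambda_\xi=b\lim_n\bigl(M_nu_n(x_0)\bigr)^{-1}>0,
\]
with $h$ harmonic. For a small ball $B$ centered at $\xi$, and for $W$ equal to $x-\xi$ or to a constant vector field, set
\[
 \mathcal P_W(u)=\int_{\partial B}\Bigl(\bigl(W\cdot\nabla u+\tfrac aN(\operatorname{div}W)u\bigr)\partial_\nu u-\tfrac12|\nabla u|^2\,W\cdot\nu\Bigr)\dd S.
\]
The Pohozaev identity and a direct computation give, respectively,
\begin{align}
 \mathcal P_W(u_n)&=-\frac1{p+1}\int_{\partial B}u_n^{p+1}\,W\cdot\nu\dd S,\label{eq:poh}\\
 \mathcal P_W\bigl(\Lambda|x-\xi|^{2-N}+h\bigr)&=-(N-2)|\mathbb S^{N-1}|\,\Lambda\,\bigl(W\cdot\nabla h+\tfrac aN(\operatorname{div}W)h\bigr)(\xi).\label{eq:poh2}
\end{align}
Dividing \eqref{eq:poh} by $u_n(x_0)^2$ and passing to the limit, we obtain
\begin{equation}\label{eq:balanced}
 h(\xi)=0,\qquad\nabla h(\xi)=0.
\end{equation}
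A pole satisfying \eqref{eq:balanced} is called \emph{balanced}.

\subsection{Location of the blow-up points}

\begin{lemma}\label{lem:axis}
Let $Z\subset\R^N_+$ have no accumulation point in $\overline{\R^N_+}\setminus\{0\}$. Let $G>0$ be harmonic in $\R^N_+\setminus Z$, with a balanced pole at each point of $Z$, and suppose that $G$ vanishes continuously on $\partial\R^N_+\setminus\{0\}$. Then
\begin{equation}\label{eq:riesz}
 G(x)=\sum_{\eta\in Z}\Lambda_\eta\bigl(|x-\eta|^{2-N}-|x-\bar\eta|^{2-N}\bigr)+\Lambda_-x_N+\Lambda_+\frac{x_N}{|x|^N},\qquad\Lambda_\pm\ge0,
\end{equation}
and $Z$ lies on the $x_N$-axis. If $G$ also vanishes continuously at $0$, then $Z$ is empty.
\end{lemma}

\begin{proof}
Formula \eqref{eq:riesz} is the Riesz--Herglotz representation of the positive superharmonic function $G$. Let $\xi\in Z$ and $y\in\partial\R^N_+$. Apply $(x-y)\cdot\nabla+a$ to the regular part of $G$ at $\xi$, and use \eqref{eq:balanced} together with
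\[
 \bigl((x-y)\cdot\nabla+a\bigr)|x-\eta|^{2-N}=a\,\frac{|\eta-y|^2-|x-y|^2}{|x-\eta|^N}.
\]
The image of $\xi$ contributes nothing, and we obtain
\begin{equation}\label{eq:convex}
\begin{aligned}
 0={}&a\sum_{\eta\ne\xi}\Lambda_\eta\bigl(|\eta-y|^2-|\xi-y|^2\bigr)\bigl(|\xi-\eta|^{-N}-|\xi-\bar\eta|^{-N}\bigr)\\
 &+\gamma\Lambda_-\xi_N+\gamma\Lambda_+\xi_N\frac{|y|^2-|\xi-y|^2}{|\xi|^{N+2}}.
\end{aligned}
\end{equation}

Suppose that some pole $\xi_0$ is off the axis. The points $y$ with $|\xi_0-y|<|y|$ form an open half-space of $\partial\R^N_+$. Choose $y$ in this half-space so that distinct poles have distinct distances to $y$; this excludes only countably many hyperplanes. There is a pole $\xi$ nearest to $y$, and $|\xi-y|<|y|$. For this $\xi$ all terms in \eqref{eq:convex} are nonnegative. Hence $Z=\{\xi\}$ and $\Lambda_\pm=0$. The regular part of $G$ at $\xi$ is then $-\Lambda_\xi(2\xi_N)^{2-N}\ne0$, a contradiction.

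If $G$ vanishes continuously at $0$, then $\Lambda_+=0$ and $Z$ does not accumulate at $0$. The same argument applies without the restriction $|\xi_0-y|<|y|$ and excludes all poles.
\end{proof}

\begin{lemma}\label{lem:boundary}
For an admissible sequence, the solutions $u_n$ are uniformly bounded near each point $y_\infty\in\partial\R^N_+\setminus\{0\}$ for large $n$.
\end{lemma}

\begin{proof}
Let $r_0=|y_\infty|/4$. For $y\in\partial\Omega_n\cap B_{r_0}(y_\infty)$, let $\varrho_n(y)$ be the largest $r\le r_0$ such that $u_n\le r^{-a}$ in $\Omega_n\cap B_r(y)$. For each fixed large $n$, this function has a positive lower bound. If the lemma fails, then along a subsequence there are $y_n\to y_\infty$ with $\varrho_n(y_n)\to0$.

We use the doubling argument of \cite{PQS}. Fix $k_n=\varrho_n(y_n)^{-1/2}$. Replace $y_n$ by a boundary point within distance $k_n\varrho_n(y_n)$ at which $\varrho_n$ is less than half as large, and repeat as long as such a point exists. The process stops after finitely many steps and moves $y_n$ by at most $2/k_n$.

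Now rescale about $y_n$ by the factor $\varrho_n(y_n)$. The rescaled domains converge locally in $C^2$ to $\R^N_+$. The rescaled solutions $\hat u_n$ satisfy $\sup_{B_1}\hat u_n=1$. On each compact set and for large $n$, they also satisfy $\hat u_n\le2^a$ within distance $1/2$ of the boundary.

If $\hat u_n$ is locally bounded, a limit contradicts the Liouville theorem. Otherwise Lemma \ref{lem:interior} and the boundary Harnack inequality produce a function $G$ with at least one pole, all of whose poles are balanced, and which vanishes continuously on all of $\partial\R^N_+$. This contradicts Lemma \ref{lem:axis}.
\end{proof}

\subsection{Balanced configurations}

In cylindrical variables, a function as in Lemma \ref{lem:axis} has the form
\begin{equation}\label{eq:config}
 G=\sum_j\Lambda_jK\bigl(\cdot,(t_j,e_N)\bigr)+\bigl(\Lambda_+e^{\gamma t}+\Lambda_-e^{-\gamma t}\bigr)z_N,\qquad\Lambda_j>0,\quad\Lambda_\pm\ge0.
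\end{equation}
The $t_j$ are increasing and locally finite, and there may be none. Condition \eqref{eq:balanced} becomes
\begin{align}
 \sum_{k\ne j}\Lambda_kg(|t_k-t_j|)+\Lambda_+e^{\gamma t_j}+\Lambda_-e^{-\gamma t_j}&=2^{2-N}\Lambda_j,\label{eq:mass}\\
 \sum_{k>j}\Lambda_k|g'(t_k-t_j)|+\gamma\Lambda_+e^{\gamma t_j}&=\sum_{k<j}\Lambda_k|g'(t_j-t_k)|+\gamma\Lambda_-e^{-\gamma t_j}.\label{eq:force}
\end{align}
We call such a positive function $G$ a \emph{balanced configuration}. The three preceding lemmas and the linear theory give the following alternative.

\begin{proposition}\label{prop:alt}
Let $v_n$ be admissible and $\eps_n=v_n(0,z_0)$. Along a subsequence, one of the following holds.
\begin{enumerate}
\item[(A)] $v_n$ converges in $C^1_{\rm loc}(\overline\Sigma)$ to an entire solution.
\item[(B)] $\eps_n\to0$, and $v_n/\eps_n$ converges to a balanced configuration $G$, in $C^1_{\rm loc}$ and weakly in $W^{2,q}_{\rm loc}$ on $\overline\Sigma$ minus the poles. Near the $j$-th pole, $v_n$ satisfies \eqref{eq:bubble} in normal coordinates, with heights $M_n$ such that $M_n\eps_n\to b/\Lambda_j$.
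\end{enumerate}
\end{proposition}

Arguing by contradiction with admissible sequences, we obtain uniform estimates.

\begin{corollary}\label{cor:uniform}
There is $C=C(N)$ such that the following estimates hold for entire solutions at all $t$, and for the profile of each local solution at all sufficiently large $t$:
\begin{gather*}
 \eps(t)\le C,\qquad|\eps'(t)|\le C\eps(t),\qquad C^{-1}\eps(t)z_N\le v(t,z)\le C\eps(t)^{-1}z_N,\\
 \int_t^{t+1}\!\!\int_{\Sp}v^{p+1}\le C,\qquad\|v\|_{W^{2,q}((t,t+1)\times\{\theta>\pi/5\})}\le C\eps(t).
\end{gather*}
\end{corollary}

For a profile, let $H(v;t)$ denote the integral \eqref{eq:H} at time $t$. Its derivative in $t$ is $\int_{\Sp}v_t\,\mathcal Ev\dd\sigma$. By Corollary \ref{cor:uniform}, its total variation on $[t,t+1]$ is at most $C_\Omega e^{-t}\eps(t)^2$, so it converges as $t\to\infty$. Since $\Theta$ is the identity near the axis, the same corollary shows that $H(v;t)$ differs by $o(1)$ from the integral in Theorem \ref{thm:local} at $r=e^{-t}$. Thus $H(u)$ exists, and
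\begin{equation}\label{eq:drift}
 |H(v;t)-H(u)|\le C_\Omega e^{-t}\sup_{s\ge t}\eps(s)^2.
\end{equation}

Let $\cH$ be the quadratic part of \eqref{eq:H}. In case (B) we have $H(v_n;t)/\eps_n^2\to\cH(G)$ on every slice without a pole. On bounded intervals the variation of $H(v_n;\cdot)$ is $o(\eps_n^2)$. Hence $\cH(G)$ does not depend on the slice, and
\begin{equation}\label{eq:Hlimit}
 H(v_n;0)/\eps_n^2\to\cH(G).
\end{equation}
In particular, in the setting of Corollary \ref{cor:uniform},
\begin{equation}\label{eq:Hupper}
 |H(v;t)|\le C\eps(t)^2.
\end{equation}

The generating function of the Gegenbauer polynomials $C^a_m$ gives
\begin{equation}\label{eq:gegen}
 K((t,z),P)=2\sum_{m\ \rm odd}e^{-(m+a)|t|}C_m^a(z_N),\qquad t\ne0.
\end{equation}
Since $C_m^a(1)>0$, we have $g>0$, $g'<0$ and $g''>0$. All three functions are comparable in size to $e^{-\gamma t}$ for $t\ge1$.

\begin{lemma}\label{lem:Hconfig}
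A balanced configuration satisfies $\cH(G)\ge0$. Equality holds only if $G$ is a multiple of $e^{\gamma t}z_N$ or of $e^{-\gamma t}z_N$.
\end{lemma}

\begin{proof}
Near a slice without a pole, \eqref{eq:gegen} gives
\[
 G=\sum_{m\ \rm odd}\bigl(c_m^+e^{(m+a)t}+c_m^-e^{-(m+a)t}\bigr)C_m^a(z_N),\qquad c_m^\pm\ge0.
\]
The functions $C_m^a(z_N)$, $m$ odd, are orthogonal on $\Sp$ and are eigenfunctions of $-\Delta_z+a^2$ with eigenvalues $(m+a)^2$. Therefore
\[
 \cH(G)=2\sum_{m\ \rm odd}(m+a)^2c_m^+c_m^-\|C_m^a\|^2_{L^2(\Sp)}\ge0.
\]
Suppose that $G$ has a pole at $t_j$. The two sides of \eqref{eq:force} cannot both vanish, by \eqref{eq:mass}, so both are positive. On a slice just to the left of $t_j$ we then have $c_1^+c_1^->0$. If $G$ has no pole, $\cH(G)$ is a positive multiple of $\Lambda_+\Lambda_-$.
\end{proof}

\section{Positivity of the Hamiltonian and uniform bounds}\label{sec:bounds}

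\subsection{Positivity of the Hamiltonian}

\begin{lemma}\label{lem:noneck}
Every entire solution satisfies $\inf_{\R}\eps>0$.
\end{lemma}

\begin{proof}
Otherwise $H(v)=0$ by \eqref{eq:Hupper}. Consider any sequence of translates with $\eps_n\to0$. By \eqref{eq:Hlimit} and Lemma \ref{lem:Hconfig}, every limit in Proposition \ref{prop:alt} is a multiple of $e^{\pm\gamma t}z_N$. Hence there is $\eps_0>0$ such that
\[
 |\eps'(t)|\ge(\gamma-\tfrac12)\eps(t)\quad\text{and}\quad v(t,\cdot)\le C\eps(t)\qquad\text{whenever }\eps(t)<\eps_0.
\]
Take $t_1$ with $\eps(t_1)<\eps_0$. After reflecting in $t$ if necessary, we may assume that $\eps'(t_1)<0$. Then $\eps$ decreases on $[t_1,\infty)$, and $v\le Ce^{-(\gamma-1/2)t}$ there. This means $u(x)\le C|x|^{1/2}$ near $0$, contrary to the Liouville theorem.
\end{proof}

The next symmetry result is due to Xiong \cite[Proposition 1.1]{X}. We recall the short argument.

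\begin{lemma}\label{lem:symmetry}
Every solution of \eqref{eq:half} depends only on $|x'|$ and $x_N$, and $\partial_1u<0$ where $x_1>0$.
\end{lemma}

\begin{proof}
For $y\in\partial\R^N_+$ and $0<\lambda<|y|$, let $u_\lambda$ be the Kelvin transform of $u$ in $\partial B_\lambda(y)$, and let $B^+=B_\lambda(y)\cap\R^N_+$. The function $w=(u-u_\lambda)_+\le u$ vanishes continuously on $\partial B^+$. It satisfies $-\Delta w\le pu^{p-1}w$, and $u$ is bounded in $B^+$. By the maximum principle for sets of small measure \cite{BN}, $w=0$ whenever $\{w>0\}$ has small measure. This is so for small $\lambda$.

If $w=0$, then $u<u_\lambda$ in $B^+$, because $u\equiv u_\lambda$ would make $u$ vanish continuously at $0$. The set $\{w>0\}$ therefore has small measure for nearby values of $\lambda$. By continuity, $u\le u_\lambda$ in $B^+$ for all $\lambda<|y|$.

Take $y=Re$ and $\lambda=R-s$, where $e$ is a horizontal unit vector and $s>0$, and let $R\to\infty$. We obtain $u(x)\le u(x-2(x\cdot e-s)e)$ for $x\cdot e>s$. This gives the symmetry and $\partial_1u\le0$ for $x_1>0$. The inequality is strict by the strong maximum principle, since $u$ cannot depend on $x_N$ alone.
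\end{proof}

\begin{proposition}\label{prop:positive}
Every entire solution satisfies $H(v)>0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:symmetry}, $v=v(t,\theta)$. Set
\[
 f=a\sin\theta\,v-\cos\theta\,v_\theta,\qquad k=\sin\theta\,v_t,\qquad Y_\pm=e^{\pm t}(f\pm k).
\]
Then $Y_+=-|x|^a\,\partial u/\partial|x'|$, and $Y_-$ arises in the same way from the solution $v(-t,\theta)$. Thus both functions are positive for $0<\theta<\pi/2$, vanish on $\partial\Sigma$, and solve
\[
 \Bigl(\cL+\frac{N-2}{\sin^2\theta}-pv^{p-1}\Bigr)Y=0.
\]
By Hopf's lemma for $\partial_1u$, on $\{x_1=0\}$ and on $\{x_N=0\}$, the functions $(f\pm k)/(\sin\theta\cos\theta)$ are positive and continuous for $0\le\theta\le\pi/2$. By Lemma \ref{lem:noneck}, Corollary \ref{cor:uniform} and Schauder estimates, the translates of $v$ are precompact in $C^3_{\rm loc}(\overline\Sigma)$, and their limits are entire solutions. So these two functions are bounded above and below, and
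\[
 R:=Y_+/Y_-\asymp e^{2t}.
\]

The vector field $Y_-^2\nabla R=Y_-\nabla Y_+-Y_+\nabla Y_-$ is divergence free and vanishes on $\partial\Sigma$. Let $\Phi$ be smooth and nondecreasing, with $\Phi=0$ on $(0,1]$ and $\Phi=1$ on $[2,\infty)$. Testing against $\Phi(R)$, we obtain, for large $t$,
\[
 \mathcal W:=\int_{\Sp}\bigl(Y_-\partial_tY_+-Y_+\partial_tY_-\bigr)\dd\sigma=\int_\Sigma Y_-^2\,\Phi'(R)|\nabla R|^2>0.
\]

It remains to identify $\mathcal W$. By definition, $\mathcal W=2\int(f^2-k^2+fk_t-kf_t)\dd\sigma$, and the equation gives $k_t=\sin\theta\,(-\Delta_zv+a^2v-v^p)$. We integrate by parts, using $f=0$ at the equator and
\[
 \int\sin\theta\cos\theta\,F_\theta\dd\sigma=-\int\bigl((N-1)\cos^2\theta-\sin^2\theta\bigr)F\dd\sigma
\]
for $F=v_t^2$, $v^2$, $v_\theta^2$ and $v^{p+1}$. Since $a+\frac12=\frac{N-1}2$ and $a-\frac1{p+1}=\frac{N-1}{p+1}$, the result is
\begin{gather*}
 \int(k^2+kf_t)=\frac{N-1}2\int v_t^2,\qquad\int f\sin\theta\,v^p=\frac{N-1}{p+1}\int v^{p+1},\\
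 \int\bigl(f^2+f\sin\theta\,(-\Delta_zv+a^2v)\bigr)=\frac{N-1}2\int(v_\theta^2+a^2v^2).
\end{gather*}
Hence $\mathcal W=2(N-1)H(v)$.
\end{proof}

\subsection{Two-sided bounds}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We claim that $H(v)\ge c\sup\eps^2$ with $c=c(N)>0$. Otherwise there are entire solutions $v_n$, translated so that $\eps_n\ge\frac12\sup_tv_n(t,z_0)$, with $H(v_n)/\eps_n^2\to0$. In case (A) the limit has zero Hamiltonian, contrary to Proposition \ref{prop:positive}. In case (B) we have $\cH(G)=0$ and $G(\cdot,z_0)\le2$, contrary to Lemma \ref{lem:Hconfig}. Together with \eqref{eq:Hupper}, the claim gives
\begin{equation}\label{eq:epsH}
 \eps(t)\asymp H(v)^{1/2}\qquad\text{for all }t.
\end{equation}
Everything except the lower bound for $\sup v$ now follows from Corollary \ref{cor:uniform}.

Suppose that $H(v_n)(\sup v_n)^2\to0$. By \eqref{eq:epsH}, $H(v_n)\to0$ and case (B) occurs with $G(\cdot,z_0)$ bounded. Then $\Lambda_\pm=0$, so $G$ has a pole. Hence $\sup v_n\ge M_n\asymp\eps_n^{-1}\asymp H(v_n)^{-1/2}$, a contradiction.
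\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(i), (ii)]
Let $v$ be the profile of $u$. Suppose first that $\liminf_{t\to\infty}\eps(t)>0$. Every sequence $v(\cdot+s_n,\cdot)$ with $s_n\to\infty$ has a subsequence converging in $C^1_{\rm loc}(\overline\Sigma)$ to an entire solution with Hamiltonian $H(u)$. Hence $H(u)>0$. The estimates \eqref{eq:bounds} and \eqref{eq:epsH} pass to $v$ for large $t$, with larger constants depending only on $N$. This gives (ii), and the singularity is not removable.

Now suppose that $\liminf\eps=0$. By \eqref{eq:Hupper}, $H(u)=0$. Case (A) is then excluded by Proposition \ref{prop:positive}, so $\eps(t)\to0$. The set
\[
 S=\{t:\ \eps(t)\ge\eps(s)\text{ for all }s\ge t\}
\]
is closed and unbounded. For $t\in S$, \eqref{eq:drift} gives $|H(v;t)|\le C_\Omega e^{-t}\eps(t)^2$. Every limit $G$ along $S$ thus has $\cH(G)=0$ and $G(s,z_0)\le1$ for $s\ge0$. It is therefore a multiple of $e^{-\gamma t}z_N$. Consequently,
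\[
 \eps'(t)\le-(\gamma-\tfrac12)\eps(t)\quad\text{and}\quad v(t,\cdot)\le C\eps(t)\qquad\text{for all large }t\in S.
\]
If $(t_1,t_2)$ is a component of the complement of $S$, then $\eps<\eps(t_2)$ on it, so $\eps'(t_2)\ge0$. This is impossible for large $t_2$. Thus $S$ contains a half-line, and $u(x)\le C|x|^{1/2}$ near $0$.
\end{proof}

\section{Rigidity of balanced chains}\label{sec:chains}

By \eqref{eq:Tstar}, the periodic chain
\[
 G^*:=\sum_{j\in\mathbb Z}K(\cdot,P_j^*),\qquad P_j^*=(jT^*,e_N),
\]
is a balanced configuration. We prove its uniqueness and its infinitesimal rigidity with the same summation by parts.

\begin{lemma}\label{lem:sum}
Let $(e_i)_{i\in\mathbb Z}$ be bounded. Let $A_{jk}$, $j\ne k$, and $F_{jk}$, $j<k$, be $O(e^{-c|k-j|})$ for some $c>0$, and suppose that
\[
 \sum_{k\ne j}A_{jk}=0\quad\text{for every }j,\qquad\sum_{(j,k):\,j\le i<k}F_{jk}=0\quad\text{for every }i.
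\]
Suppose also that
\[
 Q_{jk}:=A_{jk}+A_{kj}+F_{jk}\sum_{j\le i<k}e_i\ge0\qquad\text{for all }j<k.
\]
Then $\sum_{j<k}Q_{jk}<\infty$. If, in addition, $e_j\to0$ and $A_{j,j+m}\to0$ as $|j|\to\infty$ for every $m\ne0$, then all $Q_{jk}$ vanish.
\end{lemma}

\begin{proof}
Let $\chi_j$ be the indicator function of $\{|j|\le n\}$. The two summation hypotheses give
\[
 \sum_{j<k}\chi_jQ_{jk}=\sum_{j<k}(\chi_j-\chi_k)A_{kj}+\sum_{j<k}F_{jk}\sum_{j\le i<k}(\chi_j-\chi_i)e_i.
\]
Only pairs that straddle an endpoint of $[-n,n]$ contribute on the right, and at most $2m$ of them have $k-j=m$. The right side is therefore bounded independently of $n$. Under the additional hypothesis, it tends to zero by dominated convergence.
\end{proof}

\subsection{Uniqueness of the chain}

\begin{proposition}\label{prop:chain}
Let $G$ be a balanced configuration with $G(t,z_0)\asymp1$ for all $t\in\R$. Then $G$ is a multiple of a translate of $G^*$.
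\end{proposition}

\begin{proof}
Clearly $\Lambda_\pm=0$. Since $K((t,z_0),P)\asymp e^{-\gamma|t|}$, we have
\begin{equation}\label{eq:sumL}
 \sum_k\Lambda_ke^{-\gamma|t-t_k|}\asymp1.
\end{equation}
In particular, $\Lambda_k\le C$. Using \eqref{eq:mass} at two poles, we get $g(|t_k-t_j|)\le2^{2-N}$, so the poles are uniformly separated. By \eqref{eq:sumL}, they then form a doubly infinite sequence with bounded gaps. Finally, \eqref{eq:mass} and \eqref{eq:sumL} give $\Lambda_j\ge c>0$.

Multiplying \eqref{eq:force} by $\Lambda_j$ shows that the negative number $\sum_{j\le i<k}\Lambda_j\Lambda_kg'(t_k-t_j)$ is independent of $i$. After multiplying $G$ by a constant, we may assume that it equals $\sum_{j\le i<k}g'((k-j)T^*)$. For a pair $j\ne k$, write $s=|t_k-t_j|$ and $s^*=|k-j|T^*$. Set
\begin{gather*}
 e_i=t_{i+1}-t_i-T^*,\qquad F_{jk}=\Lambda_j\Lambda_kg'(s)-g'(s^*),\\
 A_{jk}=\frac{\Lambda_j^2-1}2\Bigl(g(s^*)-\frac{\Lambda_k}{\Lambda_j}g(s)\Bigr).
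\end{gather*}
The two summation hypotheses of Lemma \ref{lem:sum} follow from \eqref{eq:Tstar}, \eqref{eq:mass} and our normalization. Let $\mathcal R(x,y)=g(x)-g(y)-g'(y)(x-y)$, which is positive for $x\ne y$. Expanding both sides, one checks that
\[
 Q_{jk}=\Lambda_j\Lambda_k\mathcal R(s^*,s)+\mathcal R(s,s^*)+\frac{(\Lambda_j-\Lambda_k)^2}2\Bigl(g(s^*)+\frac{g(s)}{\Lambda_j\Lambda_k}\Bigr)\ge0.
\]
Thus $\sum_jQ_{j,j+1}<\infty$, so $e_j\to0$ and $\Lambda_{j+1}-\Lambda_j\to0$ as $|j|\to\infty$. It follows that $A_{j,j+m}\to0$. By Lemma \ref{lem:sum}, all $Q_{jk}$ vanish. Hence all gaps equal $T^*$ and all $\Lambda_j$ coincide.
\end{proof}

\subsection{The linearized balancing conditions}

Deform $G^*$ by changing the $k$-th weight at rate $\alpha_k$ and moving the $k$-th pole with velocity $(\tau_k,\zeta_k)\in\R\times\R^{N-1}$. We differentiate the value and the gradient of the regular part at the moving $j$-th pole. Let $g_{jk}$, $g'_{jk}$ and $g''_{jk}$ be the values of $g$, $g'$ and $g''$ at $|k-j|T^*$, and put
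\begin{gather*}
 E_{jk}=\operatorname{sgn}(k-j)(\tau_k-\tau_j),\qquad F_{jk}=g'_{jk}(\alpha_j+\alpha_k)+g''_{jk}E_{jk},\\
 \omega^\pm_{jk}=\bigl(2\cosh((k-j)T^*)\pm2\bigr)^{-\gamma}.
\end{gather*}
By \eqref{eq:Tstar}, the value and the $t$-derivative are stationary if and only if
\begin{equation}\label{eq:lin1}
 \sum_{k\ne j}\bigl(g_{jk}(\alpha_k-\alpha_j)+g'_{jk}E_{jk}\bigr)=0,\qquad\sum_{k>j}F_{jk}=\sum_{k<j}F_{jk}.
\end{equation}
For points $z,\eta$ near $e_N$ with horizontal parts $z',\eta'$, we have $2z\cdot\eta=2-|z'-\eta'|^2$ and $2z\cdot\bar\eta=-2+|z'+\eta'|^2$ up to fourth order terms. Hence the horizontal gradient is stationary if and only if
\begin{equation}\label{eq:lin2}
 \Bigl(2\cdot4^{-\gamma}+\sum_{k\ne j}(\omega^-_{jk}+\omega^+_{jk})\Bigr)\zeta_j=\sum_{k\ne j}(\omega^-_{jk}-\omega^+_{jk})\zeta_k.
\end{equation}

\begin{lemma}\label{lem:linear}
Suppose that $\alpha_j$, $\zeta_j$ and $\tau_{j+1}-\tau_j$ are bounded and satisfy \eqref{eq:lin1} and \eqref{eq:lin2} for all $j$. Then $\zeta_j=0$, and $\alpha_j$ and $\tau_j$ are independent of $j$.
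\end{lemma}

\begin{proof}
Since $\omega^-_{jk}>\omega^+_{jk}>0$, taking the supremum of $|\zeta_j|$ in \eqref{eq:lin2} gives $\zeta_j=0$.

By \eqref{eq:lin1}, the sum $\sum_{j\le i<k}F_{jk}$ is independent of $i$. Subtracting a constant from all $\alpha_j$ preserves \eqref{eq:lin1}, and we choose the constant so that this sum vanishes. Apply Lemma \ref{lem:sum} with
\[
 e_i=\tau_{i+1}-\tau_i,\qquad A_{jk}=-\alpha_j\bigl(g_{jk}(\alpha_k-\alpha_j)+g'_{jk}E_{jk}\bigr).
\]
Here $Q_{jk}=g_{jk}(\alpha_k-\alpha_j)^2+g''_{jk}E_{jk}^2\ge0$. Summability gives $e_j\to0$ and $\alpha_{j+1}-\alpha_j\to0$, hence $A_{j,j+m}\to0$. Therefore all $Q_{jk}$ vanish.
\end{proof}

\section{Uniqueness and connection to the global continuum}\label{sec:unique}

\subsection{Solutions with small Hamiltonian}

For a solution with invariant $H>0$, set $\sigma=(H/\cH(G^*))^{1/2}$. We call an admissible sequence \emph{concentrating} if the invariants $H_n$ of the underlying solutions are positive and tend to $0$, and
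\[
 v_n(t,z_0)\asymp H_n^{1/2},\qquad|H(v_n;t)-H_n|\le H_n/n\qquad\text{for }|t|\le n.
\]
By Section \ref{sec:bounds}, the last two conditions are automatic for entire solutions, and they hold for profiles that are translated far enough. Fix $r=\frac1{20}\min\{1,T^*\}$. A \emph{peak} of $v$ is a point $X$ with $v(X)\ge1$ at which $v$ attains its maximum over $\cB_r(X)$.

\begin{lemma}\label{lem:peaks}
For a concentrating sequence, $v_n/\sigma_n$ converges along a subsequence to a translate of $G^*$, in the sense of Proposition \ref{prop:alt}. On each compact set and for large $n$, there is exactly one peak near each pole and there are no other peaks. The peaks converge to the poles, and their heights satisfy $M_n\sigma_n\to b$.
\end{lemma}

\begin{proof}
Case (B) occurs with $G(\cdot,z_0)\asymp1$. Proposition \ref{prop:chain} identifies $G$ up to a factor, and \eqref{eq:Hlimit} determines the factor. Away from the poles $v_n\to0$. A peak close to a pole maximizes $v_n$ on a fixed ball about that pole. By \eqref{eq:bubble} it lies within $O(M_n^{-1/a})$ of the center of the bubble. It is then unique, because $U$ has a unique and nondegenerate maximum.
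\end{proof}

It follows that, if $H$ is small, the peaks of an entire solution form a sequence $(t_j,z_j)$, $j\in\mathbb Z$, with
\[
 |t_{j+1}-t_j-T^*|+|z_j-e_N|<r/10.
\]
The same holds for the peaks of a profile at large $t$.

By \eqref{eq:family} and Theorem \ref{thm:main}(i), $H(v_\mu)$ is a positive continuous function of $\mu$ that tends to $0$ as $\mu\downarrow0$. For each small $H$ we can therefore choose $\mu\le\mu_0/2$ with $H(v_\mu)=H$, and then $\mu\to0$ as $H\to0$. Set $V_H=v_\mu$ and $T_H=T(\mu)$. The peaks of $V_H$ are the points $(jT_H,e_N)$.

Let $v$ be an entire solution or a profile with the same invariant $H$. Let $\mathcal I_j$ be the isometry $(t,z)\mapsto(t+t_j,R_jz)$ of the full cylinder, where $R_j$ is the rotation in the plane of $e_N$ and $z_j$ that takes $e_N$ to $z_j$. Put $O=(\overline\Sigma\cap\{|t|\le\frac34T^*\})\setminus\cB_r(P)$. We measure the distance from $v$ to $V_H$ near the $j$-th peak by
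\begin{equation}\label{eq:D}
 D_j=|t_{j+1}-t_j-T_H|+|z_j-e_N|+\sup_{\cB_{2r}(P)}\frac{|v\circ\mathcal I_j-V_H|}{V_H}+\frac1\sigma\sup_O|v(\cdot+t_j,\cdot)-V_H|.
\end{equation}
By Section \ref{sec:bounds}, $D_j$ is bounded in $j$.

\subsection{The contraction estimate}

\begin{proposition}\label{prop:contraction}
There are $H_*>0$ and $L\in\mathbb N$, depending only on $N$, such that the following holds for $0<H<H_*$. For an entire solution,
\[
 D_j\le\tfrac12\max_{|k-j|\le L}D_k\qquad\text{for all }j.
\]
For the profile of a local solution,
\[
 D_j\le\tfrac12\max_{|k-j|\le L}D_k+e^{-t_j/2}\qquad\text{for all sufficiently large }j.
\]
\end{proposition}

\begin{proof}
Suppose not. For each $n$ there are a solution $v_n$ with invariant $H_n<1/n$ and an index $j$ for which the inequality fails with $L=n$. Let $\delta_n=D_j>0$.

For a profile, $j$ can be taken arbitrarily large, and $\delta_n>e^{-t_j/2}$. We take $j$ so large that the sequence translated by $t_j$ is concentrating. By \eqref{eq:profile} and \eqref{eq:drift}, we may also require that the coefficients of $\mathcal E$ be at most $\delta_n/n$ and that $|H(v_n;t)-H_n|\le\delta_nH_n/n$ for $|t-t_j|\le n$.

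In both cases we translate and relabel so that $j=0$ and $t_0=0$. Then
\begin{equation}\label{eq:normal}
 D_0=\delta_n,\qquad D_j\le2\delta_n\quad\text{for }|j|\le n.
\end{equation}
Write $V_n=V_{H_n}$ and $T_n=T_{H_n}$. By Lemma \ref{lem:peaks}, both $v_n/\sigma_n$ and $V_n/\sigma_n$ converge to $G^*$.

\medskip
\emph{Step 1. The limit away from the poles.}
After passing to a subsequence,
\[
 \frac{t_j-jT_n}{\delta_n}\to\tau_j,\qquad\frac{z_j-e_N}{\delta_n}\to(\zeta_j,0),
\]
where $\tau_0=0$, $|\tau_{j+1}-\tau_j|\le2$ and $|\zeta_j|\le2$. Set $w_n=(v_n-V_n)/(\delta_n\sigma_n)$. Away from the poles we have $|\nabla V_n|\le C\sigma_n$. Hence \eqref{eq:normal} and the periodicity of $V_n$ show that $w_n$ is bounded on compact subsets of $\overline\Sigma\setminus\{P_j^*\}_j$.

On such sets $\cL w_n\to0$ in $L^q$, by Corollary \ref{cor:uniform} and our choice of $j$. Thus a subsequence converges in $C^1_{\rm loc}(\overline\Sigma\setminus\{P_j^*\}_j)$ to a function $w$ with
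\[
 \cL w=0,\qquad w=0\text{ on }\partial\Sigma,\qquad|w|\le C(1+|t|)\text{ outside }\textstyle\bigcup_j\cB_r(P_j^*).
\]

\medskip
\emph{Step 2. The limit near a pole.}
Let $X_j$ be the Killing field of the full cylinder obtained as the sum of $\tau_j\partial_t$ and the infinitesimal rotation that moves $e_N$ in the direction $\zeta_j$. Writing $v_n\circ\mathcal I_j-V_n=(v_n-V_n)\circ\mathcal I_j+(V_n\circ\mathcal I_j-V_n)$, we obtain
\[
 \frac{v_n\circ\mathcal I_j-V_n}{\delta_n\sigma_n}\longrightarrow w_j^\sharp:=w(\cdot+jT^*,\cdot)+X_jG^*\qquad\text{in }C^1_{\rm loc}(\cB_{4r}(P)\setminus\{P\}).
\]
By \eqref{eq:normal}, $|w_j^\sharp|\le2G^*$ near $P$. Since $\cL w_j^\sharp=0$ away from $P$, it follows that
\[
 w_j^\sharp=\alpha_j\Gamma(\cdot,P)+\varrho_j,\qquad|\alpha_j|\le2,
\]
where $\varrho_j$ is smooth and $\cL\varrho_j=0$.

Both $v_n\circ\mathcal I_j$ and $V_n$ solve $\cL v=v^p$ in $\cB_{4r}(P)$. In Euclidean variables, subtract their identities \eqref{eq:poh} and divide by $\delta_n\sigma_n^2$. The right side is $O(\sigma_n^{p-1})$. In the limit, the derivative of $s\mapsto\mathcal P_W(G^*+sw_j^\sharp)$ vanishes at $s=0$. Since the pole of $G^*$ is balanced, \eqref{eq:poh2} gives
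\begin{equation}\label{eq:rho}
 \varrho_j(P)=0,\qquad\nabla\varrho_j(P)=0.
\end{equation}

\medskip
\emph{Step 3. The limit vanishes.}
Let $Y_k(s)$ be the integral curve of $X_k$ through $P_k^*$, and define
\[
 \tilde w=\sum_k\frac{\dd}{\dd s}\Big|_{s=0}(1+s\alpha_k)K(\cdot,Y_k(s)).
\]
The kernel $\Gamma$ is invariant under isometries. Hence near $P_j^*$ both $w$ and $\tilde w$ equal $(\alpha_j-X_j)\Gamma(\cdot,P_j^*)$ plus a smooth function. Their difference solves $\cL(w-\tilde w)=0$ in $\Sigma$, vanishes on $\partial\Sigma$, and grows at most linearly. Comparison with small multiples of $\cosh(at)$ gives $w=\tilde w$.

Consequently, $\varrho_j$ is the derivative of the regular part of the deformed chain, taken in the frame that moves with its $j$-th pole. So \eqref{eq:rho} is the system \eqref{eq:lin1}--\eqref{eq:lin2}. By Lemma \ref{lem:linear} and $\tau_0=0$, we have $\tau_j=0$, $\zeta_j=0$ and $w=\alpha G^*$ for a constant $\alpha$. On the slice $t=T^*/2$,
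\[
 0=\lim_n\frac{H(v_n;T^*/2)-H(V_n)}{\delta_n\sigma_n^2}=2\alpha\,\cH(G^*).
\]
Thus $w=0$ and $w_0^\sharp=0$. The first, second and fourth terms of $D_0$ in \eqref{eq:D} are therefore $o(\delta_n)$.

\medskip
\emph{Step 4. The core and the neck.}
It remains to treat the third term. Let $\varphi_n=(v_n\circ\mathcal I_0-V_n)/\delta_n$ and $M_n=V_n(P)$. In $\cB=\cB_{2r}(P)$ we have
\[
 \cL\varphi_n=c_n\varphi_n,\qquad0\le c_n\le CV_n^{p-1},\qquad|\varphi_n|\le V_n,\qquad\nabla\varphi_n(P)=0.
\]
By Step 3, $M_n\varphi_n\to0$ locally uniformly in $\overline\cB\setminus\{P\}$.

The heights of the two bubbles have ratio tending to $1$. Hence a subsequence of the rescaled functions $M_n^{-1}\varphi_n(\exp_P(M_n^{-1/a}y))$ converges in $C^1_{\rm loc}(\R^N)$ to a solution of
\[
 -\Delta\varphi=pU^{p-1}\varphi,\qquad|\varphi|\le U,\qquad\nabla\varphi(0)=0.
\]
By the nondegeneracy of the bubble \cite[Appendix D]{Rey}, $\varphi=c\,(aU+y\cdot\nabla U)$ for a constant $c$.

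Let $G_\cB$ be the Dirichlet Green function of $\cL$ in $\cB$. Then, uniformly in $X\in\cB$,
\begin{equation}\label{eq:green}
 \varphi_n(X)=\int_\cB G_\cB(X,Y)\,c_n\varphi_n(Y)\dd V_Y+o(M_n^{-1}).
\end{equation}
Fix $X\ne P$, multiply by $M_n$, and pass to the limit using \eqref{eq:bubble}. We obtain
\[
 0=G_\cB(X,P)\int_{\R^N}pU^{p-1}\varphi=-ac\,G_\cB(X,P)\int_{\R^N}U^p.
\]
Hence $c=0$. For each fixed $R\ge1$ we thus have $|\varphi_n|=o(V_n)$ in $\cB_{RM_n^{-1/a}}(P)$, and $|\varphi_n|\le V_n$ elsewhere in $\cB$. We insert this into \eqref{eq:green}. Note that $M_n^{-1}\le CV_n$ in $\cB$, that $G_\cB(X,Y)\le C\operatorname{dist}(X,Y)^{2-N}$, and that
\[
 \int_{\R^N}\frac{U(y)^p}{|x-y|^{N-2}}\dd y\le CU(x),\qquad\int_{|y|>R}\frac{U(y)^p}{|x-y|^{N-2}}\dd y\le CR^{-2}U(x).
\]
It follows that $\limsup_n\sup_\cB|\varphi_n|/V_n\le CR^{-2}$. Since $R$ is arbitrary, the third term of $D_0$ is also $o(\delta_n)$. This contradicts $D_0=\delta_n$.
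\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii), (iii)]
Let $v$ be an entire solution with $H(v)=H<H_*$. Taking the supremum over $j$ in Proposition \ref{prop:contraction}, we find that all $D_j$ vanish. Hence $v=V_H(\cdot-t_0,\cdot)$, which proves (ii).

Solutions with $H\ge H_*$ satisfy $v\le CH_*^{-1/2}=:M_*$ by \eqref{eq:bounds}. Together with (ii) and Schauder estimates, this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(iii)]
Let $\bar D_j=\sup_{k\ge j}D_k$. By Proposition \ref{prop:contraction},
\[
 \bar D_j\le\tfrac12\bar D_{j-L}+Ce^{-jT^*/4}
\]
for large $j$. Iteration gives $D_j\le Ce^{-\beta t_j}$ for some $\beta=\beta(N)\in(0,\frac12)$. In particular, $t_j-jT_H$ converges at this rate to a number $\tau$. Since $V_H$ is Lipschitz,
\[
 |v(t,z)-V_H(t-\tau,z)|\le Ce^{-\beta t}.
\]
The difference vanishes on $\partial\Sigma$ and solves a linear equation with a bounded potential and a source of size $O(e^{-t})$ in $L^q$ on unit slabs. It therefore satisfies the same bound in $C^1$. Since $V_H\ge cz_N$, we obtain
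\[
 v(t,z)=V_H(t-\tau,z)\bigl(1+O(e^{-\beta t})\bigr).
\]
Finally, the points $\Theta^{-1}(x)$ and $(x',x_N-\psi(x'))$ coincide in a conical neighborhood of the boundary and differ by $O(|x|^2)$ elsewhere. Replacing one by the other introduces a relative error $O(|x|)$.
\end{proof}

\end{document}
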